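# How much smoothness forces a CR map into a sphere to be analytic?

Claude

*Autonomous unpublished manuscript*

**Abstract.** Mir proved that a CR map of class $C^{N'-N+1}$ from a minimal real-analytic hypersurface in $\mathbb C^N$ with a strictly pseudoconvex point into the unit sphere of $\mathbb C^{N'}$ is real-analytic. We show that smoothness of order $(N')^{1/(N-1)}$ suffices, and that this order is optimal up to a factor $\log N'$. In particular, no finite smoothness independent of the codimension forces a proper holomorphic map between balls to be rational.

## 1. Introduction

Throughout, $N\ge2$ and $\mathbb S^{2N'-1}=\partial\mathbb B^{N'}$. A real hypersurface is *minimal* if it contains no germ of a complex hypersurface. For non-integer $s$, $C^s$ is the usual Hölder class.

### Known results

Let $M\subset\mathbb C^N$ be a connected minimal real-analytic hypersurface with a strictly pseudoconvex point, and let $f:M\to\mathbb S^{2N'-1}$ be a CR map, $N'>N$.

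- If $M$ is strictly pseudoconvex and $f\in C^{N'-N+1}$, Forstnerič [F2] proved that $f$ is real-analytic on a dense open set. It is rational if $M$ is an open piece of a sphere.
- Mir [M] proved that every $f\in C^{N'-N+1}$ extends holomorphically to a neighbourhood of all of $M$. Mir and Zaitsev [MZ] later proved that smooth germs of such maps continue along $M$.
- For maps between spheres, less smoothness suffices in small codimension: $C^2$ if $N'<2N-1$ (Huang [H]), and $C^3$ if $N'\le N(N+1)/2$ (Huang–Ji–Xu [HJX]). Hölder exponent greater than $1/2$ suffices for proper maps of balls with a Zariski dense group of symmetries [HP+].
- Continuity does not suffice (Dor [D], Hakim [Ha]), nor does Hölder continuity with exponent less than $1/6$ (Stensønes [S]).

To my knowledge, $N'-N+1$ is still the best known exponent in general codimension, even for maps between spheres; it is the one used in the recent paper [HYY]. Whether some fixed smoothness suffices in all codimensions is a well-known question (cf. [H, HJX]).

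### New results

**Theorem A.** *Let $M\subset\mathbb C^N$ be a connected minimal real-analytic hypersurface, and let $\ell\ge1$ be the maximal rank of its Levi form. Let $k$ be the least positive integer with*
$$\binom{\ell+k}{\ell}\ge N'.$$
*Let $f:M\to\mathbb S^{2N'-1}$ be a continuous CR map that is of class $C^s$, for some $s>k/2$, on some nonempty open subset of $M$. Then $f$ extends holomorphically to a neighbourhood of $M$.*

In Mir's setting $\ell=N-1$, so
$$k\le N'-N+1\qquad\text{and}\qquad k\le\big((N-1)!\,N'\big)^{1/(N-1)}.$$
Thus Theorem A improves Mir's theorem for every pair $N'>N$. For instance:

- $C^{1+\varepsilon}$ suffices if $N'\le N(N+1)/2$.
- $C^2$ suffices if $N'\le N(N+1)(N+2)/6$.
- For $N=4$ and $N'=1000$, the hypothesis $C^{997}$ becomes $C^9$.

Combined with [F2], the theorem shows that a proper holomorphic map $\mathbb B^N\to\mathbb B^{N'}$ is rational if it is $C^s$, $s>k/2$, up to some open piece of the boundary. This lowers the smoothness required in the quoted results of [H] and [HJX].

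**Theorem B.** *For each $N\ge2$ there is $c_N>0$ with the following property. For all sufficiently large $N'$ there are an integer*
$$s\ge c_N\frac{(N')^{1/(N-1)}}{\log N'}$$
*and a proper holomorphic map $\mathbb B^N\to\mathbb B^{N'}$, of class $C^s$ on the closed ball, whose boundary map is $C^\infty$ on no nonempty open set. In particular, the map is not rational.*

**Corollary.** *Let $s(N,N')$ be the infimum of those $s$ for which Mir's theorem holds with $C^s$ in place of $C^{N'-N+1}$. For large $N'$,*
$$c_N\frac{(N')^{1/(N-1)}}{\log N'}\le s(N,N')\le\frac12\big((N-1)!\,N'\big)^{1/(N-1)}.$$

I do not know whether the logarithm can be removed, or whether $s=k/2$ suffices in Theorem A.

### Methods and quoted results

The proofs in [F2, M] differentiate $|f|^2=1$ repeatedly, gaining at least one dimension at each step. We stop at the *first linear relation* among the complex-tangential derivatives of $f$. Reflection, as in the work of Lewy and Pinchuk, improves the regularity of $f$ along the span of the preceding derivatives. The relation itself improves it in all remaining directions. The factor $1/2$ comes from Stein's doubling of smoothness in complex-tangential directions [St]. For bootstrapping in the equidimensional case, see [PK].

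Theorem B is proved by an iteration in the spirit of Nash [N] and Källén [K], with theta functions as building blocks. Almost orthogonal corrections were used to construct proper maps by Løw [L] and Forstnerič [F1].

We use the following results for a connected minimal real-analytic hypersurface $M$.

**(Q1)** (Baouendi–Treves, Trépreau; see [BER].) Near each point of $M$, continuous CR functions extend holomorphically to a fixed side of $M$, continuously up to $M$. Consequently, a continuous CR function that vanishes on a nonempty open subset of $M$ vanishes identically.

**(Q2)** ([MZ, Corollary 1.5].) If $M$ is simply connected, every germ of a $C^\infty$ CR map from $M$ into a sphere extends holomorphically to a neighbourhood of $M$.

We also use three classical facts:

- Real-analytic CR functions on $M$ extend holomorphically to a neighbourhood of $M$.
- A function whose gradient is $O(\operatorname{dist}(\cdot,M)^{\varepsilon-1})$ on one side of $M$, with $0<\varepsilon<1$, is $C^\varepsilon$ up to $M$ (Hardy–Littlewood).
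- For an integer $s\ge1$, a $C^s$ CR function on the sphere extends holomorphically to the ball and is $C^s$ on its closure (Bochner).

## 2. Proof of Theorem A

### 2.1. Set-up

Put $n=N-1$. Decreasing $s$ slightly, assume $2s\notin\mathbb Z$. The Levi form has rank $\ell$ on a dense open set, so we may choose a point of rank $\ell$ near which $f$ is $C^s$.

Take affine coordinates $(z,w)\in\mathbb C^n\times\mathbb C$ centred there, with
$$M=\{\operatorname{Im}w=\phi(z,\bar z,\operatorname{Re}w)\},\qquad \phi(0)=0,\quad d\phi(0)=0.$$
By (Q1) we may assume that $f$ extends near $0$ to a holomorphic map $F$ on $\Omega=\{\operatorname{Im}w>\phi\}$. We write points of $\Omega$ as
$$Z=p+(0,iy),\qquad p\in M,\quad y>0.$$

Solving the equation of $M$ for $\bar w$ gives $(1,0)$ vector fields tangent to $M$,
$$L_j=\partial_{z_j}+a_j(z,\bar z,w)\,\partial_w,\qquad 1\le j\le n,$$
where the $a_j$ are real-analytic near $0\in\mathbb C^N$ and holomorphic in $w$.

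The $(1,0)$ part of $[\bar L_i,L_j]$ is $(\partial_{\bar z_i}a_j)\partial_w$. So on $M$ the matrix $(\partial_{\bar z_i}a_j)$ is a nonzero multiple of the Levi matrix. After a linear change of $z$, its block with $i,j\le\ell$ is invertible on a small neighbourhood $U\subset M$ of $0$ on which $f$ is $C^s$. In this section $L^\alpha=L_1^{\alpha_1}\cdots L_\ell^{\alpha_\ell}$, with $\alpha\in\mathbb N^\ell$.

Say that **$(H_s)$ holds at $p_0\in U$** if, for some integer $m>s$,
$$|\partial_w^mF(Z)|\lesssim y^{s-m}\qquad\text{for }Z\in\Omega\text{ near }p_0.$$
By Cauchy's estimates this then holds for all larger $m$. Also, $(H_s)$ implies $(H_{s'})$ for $s'<s$.

We test this condition by a Cauchy integral. The map $\psi_z(t)=t+i\phi(z,\bar z,t)$ is biholomorphic near $0\in\mathbb C$. Write $p_0=(z_0,\psi_{z_0}(t_0))$ and fix a small disc centred at $t_0\in\mathbb R$. For $p=(z,w_p)\in M$, let $\Gamma$, $D^+$, $D^-$ be the images under $\psi_z$ of its real diameter, upper half and lower half. Set
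$$I_m(u)=\frac{m!}{2\pi i}\int_\Gamma\frac{u(w)\,dw}{(w-w_p-iy)^{m+1}}.$$
The following hold uniformly for $p$ near $p_0$ and small $y$.

1. If $u$ is holomorphic on $D^+$ and continuous on its closure, then $I_m(u)=u^{(m)}(w_p+iy)+O(\sup|u|)$.
2. If $u$ is holomorphic on $D^-$ and continuous on its closure, then $I_m(u)=O(\sup|u|)$.
3. If $|u(w)|\lesssim|w-w_p|^a$ on $\Gamma$, with $0<a<m$, then $I_m(u)=O(y^{a-m})$.

The first two follow from Cauchy's formula. The third follows from $|w-w_p-iy|\gtrsim|w-w_p|+y$ on $\Gamma$.

If $f$ is $C^s$ near $p_0$, Taylor's formula gives
$$F(z,w)=P(w)+R(w),\qquad |R(w)|\lesssim|w-w_p|^s\ \text{ on }\Gamma,\tag{2.1}$$
where $P$ is a holomorphic polynomial of degree less than $s$ with uniformly bounded coefficients. Properties 1 and 3, applied to $R$, show that $(H_s)$ holds at every point of $U$.

### 2.2. Consequences of $(H_s)$

Give $L_j$ and $\partial_{\bar z_j}$, $1\le j\le n$, weight $1/2$, and give $\partial_w$ weight $1$. The weight of a composition is the sum of the weights.

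**Lemma 2.1.** *Suppose $(H_s)$ holds at $p_0$, where $s>0$ and $2s\notin\mathbb Z$. Then near $p_0$ the map $F$ is $C^s$ up to $M$, and every composition $W$ of these fields satisfies*
$$|WF(Z)|\lesssim1+y^{s-\operatorname{wt}W}.\tag{2.2}$$

*Proof.* Fix $p$ and put
$$D_j=\partial_{z_j}+a_j(p)\partial_w,\qquad b_j=a_j-a_j(p),$$
so that $L_j=D_j+b_j\partial_w$. Consider the polydisc centred at $Z$ with radii $c\sqrt y$ in the directions $D_j$ and radius $cy$ in the direction $\partial_w$. The $D_j$ are complex tangent to $M$ at $p$. So for small $c$ this polydisc lies in $\Omega$, at distance comparable to $y$ from $M$. For large $l$, Cauchy's estimates give
$$|D^\beta\partial_w^lF(Z)|\lesssim1+y^{s-l-|\beta|/2}.\tag{2.3}$$
Integration in $y$ gives (2.3) for all $l\ge0$. No logarithms occur, because $2s\notin\mathbb Z$. In particular $|\nabla^mF|\lesssim1+y^{s-m}$ for every $m$, so $F$ is $C^s$ up to $M$.

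Since $b_j(p)=0$, induction on the length of $W$ gives
$$WF=\sum c_{\beta l}\,D^\beta\partial_w^lF,\tag{2.4}$$
where $c_{\beta l}$ is smooth, with bounds uniform in $p$, and vanishes at $p$ to order at least $2l+|\beta|-2\operatorname{wt}W$. As $|Z-p|=y$, (2.2) follows from (2.3). ∎

**Lemma 2.2.** *Suppose in addition that $s>k/2$, and put $\varepsilon=\min(\frac12,s-\frac k2)$. For $|\alpha|\le k$, the map $L^\alpha F$ is $C^\varepsilon$ up to $M$ near $p_0$. For $m>s+1$,*
$$\big|\langle\partial_w^mF(Z),L^\alpha F(p)\rangle\big|\lesssim y^{s+\varepsilon-m}.\tag{2.5}$$

*Proof.* The map $L^\alpha F$ is holomorphic in $w$, so (2.2) gives $|\nabla L^\alpha F|\lesssim y^{\varepsilon-1}$. This proves the first assertion.

Next we show that, on $M$,
$$\langle F,L^\alpha F\rangle=\delta_{\alpha0}\qquad(|\alpha|\le k).\tag{2.6}$$
Let $u=L^\beta F$ with $|\beta|<k$, and write $u_y=u(\cdot+(0,iy))$. On $M$ we have $L_ju_y=(L_ju)_y+O(y)(\partial_wu)_y$. By (2.2) this converges uniformly to the boundary value of $L_ju$.

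Since $F_y$ is holomorphic, $L_j\langle u_y,F_y\rangle=\langle L_ju_y,F_y\rangle$. Letting $y\to0$ gives $L_j\langle u,F\rangle=\langle L_ju,F\rangle$ in the sense of distributions on $M$. Now (2.6) follows by induction from $|F|^2=1$.

Put $B(w)=L^\alpha F(z,w)$. The function $\bar B|_\Gamma$ extends holomorphically to $D^-$, by $\psi_z(t)\mapsto\overline{B(\psi_z(\bar t))}$. By Lemma 2.1 we may use (2.1), and (2.6) gives on $\Gamma$
$$\langle R,B(w_p)\rangle=\big(\delta_{\alpha0}-\langle P,B\rangle\big)-\langle R,B-B(w_p)\rangle.$$
Apply $I_m$. Use property 1 on the left, property 2 on the first term on the right, and property 3 with $a=s+\varepsilon$ on the last term. This gives (2.5). ∎

### 2.3. The first relation

List $\mathbb N^\ell$ in order of nondecreasing length, as $\alpha^1=0,\alpha^2,\dots$. By the definition of $k$, the first $N'$ multi-indices have length at most $k$.

Let $r\le N'$ be maximal such that $L^{\alpha^1}F,\dots,L^{\alpha^r}F$ are linearly independent at some point of $U$. Let $U'\subset U$ be the nonempty open set where they are independent.

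If $r<N'$, put $\gamma=\alpha^{r+1}$. Then
$$L^{\alpha^1}F\wedge\dots\wedge L^{\alpha^r}F\wedge L^\gamma F=0\tag{2.7}$$
on $U$. The left side is holomorphic in $w$ and continuous up to $M$. Hence (2.7) also holds in $\Omega$ near $U$, where it may be differentiated freely.

**Lemma 2.3.** *Let $p_0\in U'$, $s>k/2$ and $2s\notin\mathbb Z$. If $(H_s)$ holds at $p_0$, then so does $(H_{s+\varepsilon})$, where $\varepsilon=\min(\frac12,s-\frac k2)$.*

*Proof.* Fix an integer $m>s+k+1$. Put $u=\partial_w^mF(Z)$ and $v_i=L^{\alpha^i}F(p_0)$. Below, $o(1)$ refers to $Z\to p_0$. By Lemma 2.2,
$$|\langle u,v_i\rangle|\le o(1)|u|+O(y^{s+\varepsilon-m}),\qquad 1\le i\le r.\tag{2.8}$$
We claim that also
$$|v_1\wedge\dots\wedge v_r\wedge u|\le o(1)|u|+O(y^{s+\varepsilon-m}).\tag{2.9}$$
The sum of the left sides of (2.8) and (2.9) is a norm of $u\in\mathbb C^{N'}$. So the claim implies $|u|\lesssim y^{s+\varepsilon-m}$, as required.

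The claim is trivial if $r=N'$. Otherwise put $j=|\gamma|\le k$. By the invertibility of the Levi block, there are constant linear combinations $K_1,\dots,K_\ell$ of the $\partial_{\bar z_i}$ with $(K_ia_l)(p_0)=\delta_{il}$ for $i,l\le\ell$. Let
$$W=\partial_w^{m-j}K^\gamma,\qquad \omega=\operatorname{wt}W=m-j/2.$$

For $|\alpha|\le j$ we have
$$WL^\alpha F(Z)=\big(\gamma!\,\delta_{\alpha\gamma}+o(1)\big)u+O(y^{s+1/2-m}).\tag{2.10}$$
To see this, expand the left side as in (2.4). The $K_i$ annihilate holomorphic functions, so only terms with $|\beta|+l\le m-j+|\alpha|$ occur. All of them except $\partial_w^mF$ have $l+|\beta|/2\le m-\frac12$, and are bounded by (2.3). The term $\partial_w^mF$ occurs only if $|\alpha|=j$. Its coefficient is then $K^\gamma(b^\alpha)(Z)$, which tends to $\gamma!\,\delta_{\alpha\gamma}$.

Now apply $W$ to (2.7) and use Leibniz' rule. By (2.10), the terms in which only one factor is differentiated add up to
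$$\gamma!\;v_1\wedge\dots\wedge v_r\wedge u+o(1)|u|+O(y^{s+1/2-m}).$$

In every other term, the factors receive derivatives of weights $\omega_i$, with $\sum\omega_i=\omega$ and each $\omega_i\le\omega-\frac12$. Put $\tau=s-j/2$, so that $\tau\ge\varepsilon$ and $\tau-\omega=s-m$. By (2.2), such a term is bounded by a constant times
$$\prod_i(1+y^{\tau-\omega_i})\lesssim1+y^{\tau-\omega+1/2}+y^{2\tau-\omega}\lesssim y^{s+\varepsilon-m}.$$
This proves (2.9). ∎

### 2.4. Conclusion

Iterate Lemma 2.3, decreasing the exponent slightly when needed to keep $2s\notin\mathbb Z$. We obtain $(H_s)$ for every $s$, at every point of $U'$. By Lemma 2.1, $f\in C^\infty(U')$.

Let $S\ne\emptyset$ be the largest open subset of $M$ on which $f$ is $C^\infty$. Let $p\in M$ lie in the closure of $S$, and let $M'\subset M$ be a neighbourhood of $p$ diffeomorphic to a ball. By (Q2), the germ of $f$ at a point of $S\cap M'$ extends holomorphically to a neighbourhood of $M'$. By (Q1), the extension equals $f$ on $M'$.

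Thus $f$ is real-analytic near $p$. It follows that $S=M$ and that $f$ is real-analytic everywhere. This proves Theorem A. ∎

## 3. Proof of Theorem B

The notation of this section is independent of §2, except that $n=N-1$. Multi-indices lie in $\mathbb N^n$, and $1_j$ is the $j$-th unit multi-index.

We first construct the map on the Heisenberg hypersurface $\mathbb H=\{\operatorname{Im}w=|z|^2/2\}$, with coordinates $z$ and $t=\operatorname{Re}w$. Put
$$L_j=\partial_{z_j}+\tfrac i2\bar z_j\partial_t,\qquad \rho_\lambda(z,t)=(\lambda z,\lambda^2t).$$
The $L_j$ commute, and $[\bar L_j,L_l]=i\delta_{jl}\partial_t$. A function is CR if all $\bar L_j$ annihilate it.

### 3.1. Norms

For a smooth matrix-valued function $u$ on $\mathbb H$ and $\nu>0$, let
$$\|u\|_\nu=\sup_{j\ge0}\ \sup_{X_1,\dots,X_j}\ \frac{\sup_{\mathbb H}|X_1\cdots X_ju|}{\nu^j\sqrt{j!}}.$$
Here $X_i\in\{L_1,\dots,L_n,\bar L_1,\dots,\bar L_n\}$, and $|\cdot|$ is the operator norm. For constant $u$ we also put $\|u\|_0=|u|$. These norms are nonincreasing in $\nu$ and invariant under $u\mapsto u^*$. They satisfy
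$$\|uv\|_{\nu+\nu'}\le\|u\|_\nu\|v\|_{\nu'},\qquad \|u\circ\rho_\lambda\|_{\lambda\nu}=\|u\|_\nu,\tag{3.1}$$
$$\|X_1\cdots X_lu\|_{\nu+\nu'}\le\Big(\frac{\nu(\nu+\nu')}{\nu'}\Big)^l\sqrt{l!}\;\|u\|_\nu.\tag{3.2}$$
The product estimate is Leibniz' rule. For (3.2), use $\sqrt{(j+l)!}\le\binom{j+l}l\sqrt{j!\,l!}$ and $\binom{j+l}l\nu^j\nu'^l\le(\nu+\nu')^{j+l}$. Unless stated otherwise, we use (3.2) with $\nu'=\nu$, together with $(|\alpha|+|\beta|)!\le(2n)^{|\alpha|+|\beta|}\alpha!\,\beta!$.

**Convention.** The construction depends on a large integer $m$, and $d=m^n$. The letter $C$ denotes constants depending only on $n$. The letter $\Lambda$ denotes quantities of the form $m^C$. Both may change from one occurrence to the next.

### 3.2. Theta functions

**Lemma 3.1.** *There are a smooth CR map $\Theta:\mathbb H\to\mathbb C^d$ with $\partial_t\Theta=i\Theta$, and linear operators $D_{\alpha\beta}$ on $d\times d$ matrices, with $D_{00}=\mathrm{id}$ and $|D_{\alpha\beta}|\le\Lambda^{1+|\alpha|+|\beta|}$, such that the maps $\Theta_\alpha=L^\alpha\Theta/\sqrt{\alpha!}$ satisfy*
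$$\|\Theta_\beta^*\Theta_\alpha-\delta_{\alpha\beta}\|_4\le\Lambda\,C^{|\alpha|+|\beta|}e^{-m/6},\tag{3.3}$$
$$\|\Theta_\beta^*W\Theta_\alpha-\Theta^*(D_{\alpha\beta}W)\Theta\|_5\le\Lambda^{1+|\alpha|+|\beta|}e^{-m/6}\|W\|_1\tag{3.4}$$
*for all $\alpha,\beta$ and all $d\times d$ matrix functions $W$.*

*Proof.* Write $z=x+iy$. For $a\in\mathbb R^n$ consider the CR function
$$\varphi_a=\exp\big(iw-\tfrac12z\cdot z+2a\cdot z-|a|^2\big)=e^{i(t-x\cdot y+2a\cdot y)}e^{-|x-a|^2}.$$
Let $h=\sqrt{\pi/m}$, and let $\Theta$ have the components
$$\theta_b=(2/m)^{n/4}\sum_{l\in\mathbb Z^n,\ l\equiv b}\varphi_{hl},\qquad b\in(\mathbb Z/m)^n.$$
All congruences are modulo $m$.

Let $\mathcal K=(\mathbb Z\cap(-m/2,m/2])^{2n}$. For $\kappa=(u,v)\in\mathcal K$, define a unitary matrix by $(W_\kappa\xi)_b=e^{2\pi iv\cdot b/m}\xi_{b+u}$. These matrices form an orthogonal basis for the trace inner product. We have
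$$\Theta^*W_\kappa\Theta=\Big(\frac2m\Big)^{n/2}\sum_{u'\equiv u}e^{2ihu'\cdot y-h^2|u'|^2/2}\sum_{l\in\mathbb Z^n}e^{2\pi iv\cdot l/m}e^{-2|x-hu'/2-hl|^2}.$$
Poisson summation in $l$ gives $\Theta^*W_\kappa\Theta=\sum_{\kappa'\equiv\kappa}\chi_{\kappa'}$, where
$$\chi_{(u,v)}=\exp\Big(-\tfrac{h^2}2(|u|^2+|v|^2)-ih^2u\cdot v+2ih(u\cdot y+v\cdot x)\Big).$$

Each $\chi_{\kappa'}$ is an eigenfunction of all $L_j$ and $\bar L_j$, with eigenvalues of modulus at most $h|\kappa'|$. Since $a^j/\sqrt{j!}\le e^{a^2/2}$, this gives $\|\chi_{\kappa'}\|_2\le e^{-3h^2|\kappa'|^2/8}$. The terms with $\kappa'\ne\kappa$ have $|\kappa'|\ge m/2$. Hence
$$\Theta^*W_\kappa\Theta=\chi_\kappa+\tau_\kappa,\qquad \|\tau_\kappa\|_2\le e^{-\pi m/16}\sum_{\kappa'\in\mathbb Z^{2n}}e^{-h^2|\kappa'|^2/8}\le\Lambda e^{-m/6}.$$

The commutation relations give
$$L_j\Theta_\alpha=\sqrt{\alpha_j+1}\;\Theta_{\alpha+1_j},\qquad \bar L_j\Theta_\alpha=-\sqrt{\alpha_j}\;\Theta_{\alpha-1_j}.\tag{3.5}$$
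For constant $W$, the functions $\Phi_{\alpha\beta}=(L^\beta\Theta)^*WL^\alpha\Theta$ therefore satisfy
$$\Phi_{0\beta}=\bar L^\beta\Phi_{00},\qquad \Phi_{\alpha+1_j,\beta}=L_j\Phi_{\alpha\beta}+\beta_j\Phi_{\alpha,\beta-1_j}.$$
Solving this recursion gives $\Theta_\beta^*W\Theta_\alpha=P_{\alpha\beta}(\Theta^*W\Theta)$, where
$$P_{\alpha\beta}=\sum_{\gamma\le\alpha,\beta}\sqrt{\binom\alpha\gamma\binom\beta\gamma}\;\frac{L^{\alpha-\gamma}\bar L^{\beta-\gamma}}{\sqrt{(\alpha-\gamma)!\,(\beta-\gamma)!}}.$$
By (3.2), $\|P_{\alpha\beta}\tau_\kappa\|_4\le C^{|\alpha|+|\beta|}\|\tau_\kappa\|_2$. Since $\chi_0=1$ and $P_{\alpha\beta}1=\delta_{\alpha\beta}$, the case $\kappa=0$ gives (3.3).

For $\kappa\in\mathcal K$ we have $P_{\alpha\beta}\chi_\kappa=p_{\alpha\beta}(\kappa)\chi_\kappa$, with $|p_{\alpha\beta}(\kappa)|\le\Lambda^{|\alpha|+|\beta|}$. Define $D_{\alpha\beta}W_\kappa=p_{\alpha\beta}(\kappa)W_\kappa$.

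A matrix function expands as $W=\sum w_\kappa W_\kappa$, with $w_\kappa=d^{-1}\operatorname{tr}(W_\kappa^*W)$ and $\|w_\kappa\|_\nu\le\|W\|_\nu$. This gives the bound on $D_{\alpha\beta}$. Finally, the difference in (3.4) equals $\sum_\kappa w_\kappa\,(P_{\alpha\beta}-p_{\alpha\beta}(\kappa))\tau_\kappa$, which gives (3.4). ∎

### 3.3. Parameters

Put
$$\eta=m^{-A},\qquad q=\eta^{-8}.$$
Only finitely many different quantities $\Lambda=m^C$ occur below. Their exponents depend neither on $A$ nor on the step of the iteration. We fix $A=A(n)$ so large that $\Lambda\eta\le\frac12$ for all of them, and then take $m$ large.

Let $s$ be the largest integer with $\eta^{32s+11}\ge e^{-m/6}$, and put
$$\sigma=2s+\tfrac12,\qquad k=32s+11.$$
Then $s\sim m/(192A\log m)$ as $m\to\infty$, and
$$k\le m,\qquad e^{-m/6}\le\eta^k,\qquad q^{2\sigma}\eta^k=\eta^3.\tag{3.6}$$

For $|\alpha|,|\alpha'|\le k$ and all $\beta$ we have
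$$\|\Theta_{\alpha'}^*\Theta_\alpha-\delta_{\alpha\alpha'}\|_4\le\eta,\qquad \|L^\beta\Theta_\alpha\|_\Lambda\le2\Lambda^{|\beta|}\sqrt{\beta!}.\tag{3.7}$$
The first bound follows from (3.3) and (3.6), which also give $|\Theta_\gamma|\le2C^j$ for $|\gamma|\le k+j$. By (3.5), a word of length $j$ sends $\Theta_\alpha$ to some $c\,\Theta_\gamma$, with $|\gamma|\le k+j$ and
$$|c|^2\le(k+1)\cdots(k+j)\le(k+1)^jj!.$$
So $\|\Theta_\alpha\|_\Lambda\le2$, and (3.2) gives the second bound.

### 3.4. CR maps with almost prescribed length

For matrix functions $V,V'$ of size $4d\times d$ with finite norm $\|\cdot\|_{\eta^4}$, define
$$V^{(\beta)}=\frac{\bar L^\beta V}{\sqrt{\beta!}},\qquad TV=\sum_\beta V^{(\beta)}\Theta_\beta,\qquad Q(V,V')=\sum_{\alpha,\beta}D_{\alpha\beta}\big(V^{(\beta)*}V'^{(\alpha)}\big).$$
By (3.2), $\|V^{(\beta)}\|_{2\eta^4}\le(C\eta^4)^{|\beta|}\|V\|_{\eta^4}$. So both series converge with all derivatives.

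**Lemma 3.2.** *If $\|V\|_{\eta^4}\le2$, then $g=TV$ is CR, $\|g\|_\Lambda\le5$, and*
$$\big\|L^\alpha g/\sqrt{\alpha!}-V\Theta_\alpha\big\|_\Lambda\le\Lambda\eta^4\qquad(|\alpha|\le k),\tag{3.8}$$
$$\big\||g|^2-\Theta^*Q(V,V)\Theta\big\|_5\le\Lambda\eta^k.\tag{3.9}$$

*Proof.* We have $\bar L_jV^{(\beta)}=\sqrt{\beta_j+1}\,V^{(\beta+1_j)}$. By (3.5), the terms of $\bar L_jg$ cancel in pairs, so $g$ is CR. By Leibniz' rule,
$$\frac{L^\alpha g}{\sqrt{\alpha!}}=\sum_\beta\sum_{\gamma\le\alpha}\sqrt{\binom\alpha\gamma}\;\frac{L^\gamma\bar L^\beta V}{\sqrt{\gamma!\,\beta!}}\;\frac{L^\beta\Theta_{\alpha-\gamma}}{\sqrt{\beta!}}.$$
Here $\binom\alpha\gamma\le k^{|\gamma|}$. By (3.2) and (3.7), the term with index $(\beta,\gamma)$ has norm $\|\cdot\|_\Lambda$ at most $4(\Lambda\eta^4)^{|\beta|+|\gamma|}$. Summing gives (3.8) and $\|g\|_\Lambda\le5$.

For (3.9), sum (3.4) over $\alpha,\beta$ with $W=V^{(\beta)*}V^{(\alpha)}$. ∎

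**Lemma 3.3.** *Let $E$ be a constant $4d\times d$ matrix with $E^*E=I$. Let $\|\Pi-E\|_{\eta^7}\le\Lambda\eta^2$, and let $e$ be a real function with $\|e\|_{\eta^7}\le2\eta^2$. Then there is a $d\times d$ matrix function $Y$ such that*
$$\|Y-I\|_{\eta^5}\le\Lambda\eta^2,\qquad \big\||T(\Pi Y)|^2-1-e\big\|_\Lambda\le\Lambda\eta^k.$$

*Proof.* Put $\nu=4\eta^7$ and $\mathcal R(Y,Y')=Q(\Pi Y,\Pi Y')-Y^*Y'$. For $0\le a\le k$, (3.1) and (3.2) with $\nu'=\eta^7$ give
$$\|(\Pi Y)^{(\beta)}\|_{a\nu+2\eta^7}\le2(\Lambda\eta^7)^{|\beta|}\|Y\|_{a\nu}.$$
This controls the terms of $\mathcal R$ with $(\alpha,\beta)\ne(0,0)$. The remaining term is $Y^*(\Pi^*\Pi-I)Y'$. So there is $\varepsilon=\Lambda\eta^2\ge2\eta^2$ such that
$$\|\mathcal R(Y,Y')\|_{(a+b+1)\nu}\le\varepsilon\|Y\|_{a\nu}\|Y'\|_{b\nu}\qquad(0\le a,b\le k).$$

Define $Y_0=I$ and, for $1\le l\le k$,
$$2Y_l=\delta_{l1}\,eI-\sum_{\substack{a+b=l\\a,b\ge1}}Y_a^*Y_b-\sum_{a+b=l-1}\mathcal R(Y_a,Y_b).$$
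By induction, $\|Y_l\|_{l\nu}\le c_l\varepsilon^l$, where $c(x)=\sum_{l\ge1}c_lx^l$ is the formal solution of
$$2c=x+c^2+x(1+c)^2.$$
By the implicit function theorem this series converges near $0$, so $c_l\le C^l$.

Let $Y=\sum_{l=0}^kY_l$. Since $k\nu\le\eta^5$, the first estimate holds, and $\|\Pi Y\|_{\eta^4}\le2$. The recursion gives
$$Q(\Pi Y,\Pi Y)=(1+e)I+(Y^*-Y)+S,$$
where, with $0\le a,b\le k$,
$$S=\sum_{a+b>k}Y_a^*Y_b+\sum_{a+b\ge k}\mathcal R(Y_a,Y_b),\qquad \|S\|_1\le\Lambda(C\varepsilon)^{k+1}\le\eta^k.$$
Since $\operatorname{Re}\Theta^*(Y^*-Y)\Theta=0$, we obtain
$$\operatorname{Re}\Theta^*Q(\Pi Y,\Pi Y)\Theta=(1+e)|\Theta|^2+\operatorname{Re}\Theta^*S\Theta.$$
The second estimate now follows from (3.9) and from (3.3) with $\alpha=\beta=0$. ∎

### 3.5. The iteration

Let $E_0,E_1,E_2,E_3:\mathbb C^d\to\mathbb C^{4d}$ be the inclusions of the four coordinate blocks. Put $E_{j+3}=E_j$ for $j\ge1$, and let $R=1+q^{-2\sigma}$.

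**Proposition 3.4.** *There are matrix functions $V_0=E_0,V_1,V_2,\dots$ such that, with*
$$g_j=TV_j,\qquad G_j=\sum_{i=0}^jq^{-i\sigma}g_i\circ\rho_{q^i},$$
*the following hold for all $j\ge0$:*

- **(I)** $\|V_j-E_j\|_{\eta^4}\le\eta$ *and* $\|E_{j+1}^*V_j\|_{\eta^4}\le\eta^2$.
- **(II)** $|G_j|^2=R-q^{-2(j+1)\sigma}(1+e_j\circ\rho_{q^j})$, *where* $\|e_j\|_{1/\eta}\le\eta^2$.

*Proof.* For $j=0$, (I) is trivial. We have $e_0=q^{2\sigma}(1-|\Theta|^2)$, so (II) follows from (3.3) and (3.6).

Suppose $V_0,\dots,V_j$ have been constructed. Rescale $G_j$ to
$$H=q^{(j+1)\sigma}G_j\circ\rho_{q^{-j-1}}.$$
Then
$$L^\alpha H=\sum_{r=1}^{j+1}q^{r(\sigma-|\alpha|)}\,(L^\alpha g_{j+1-r})\circ\rho_{q^{-r}}.\tag{3.10}$$

*Step 1: the derivatives of $H$ are almost orthogonal.* For $|\alpha|\le k$, the largest coefficient in (3.10) occurs at $r_\alpha=j+1$ if $|\alpha|<\sigma$, and at $r_\alpha=1$ if $|\alpha|>\sigma$. Put $i_\alpha=j+1-r_\alpha\in\{0,j\}$ and
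$$B_\alpha=q^{-r_\alpha(\sigma-|\alpha|)}\,L^\alpha H/\sqrt{\alpha!}.$$
Since $\big|\sigma-|\alpha|\big|\ge\frac12$, the other coefficients decrease geometrically, with ratio at most $q^{-1/2}=\eta^4$. So (3.8) gives, uniformly in $j$,
$$\big\|B_\alpha-(V_{i_\alpha}\Theta_\alpha)\circ\rho_{q^{-r_\alpha}}\big\|_{\Lambda\eta^8}\le\Lambda\eta^4.$$

Let $B$ be the matrix with these columns. There are $p=\binom{n+k}n\le\Lambda$ of them. In the norm $\|\cdot\|_{\Lambda\eta^8}$, (I) and (3.7) give
$$\|B\|\le\Lambda,\quad\|B^*B-I\|\le\Lambda\eta,\quad\|E_{j+1}^*B\|\le\Lambda\eta^2,\quad\|E_{j+2}^*B\|\le\Lambda\eta.\tag{3.11}$$
For the entry $B_\beta^*B_\alpha$, use (3.7) if $i_\alpha=i_\beta$, and use $E_0^*E_j=0$ otherwise.

*Step 2: a frame exactly orthogonal to these derivatives.* Let $\Delta=\det(B^*B)$, and let $\operatorname{adj}$ denote the adjugate matrix. Put
$$\Pi=(2-\Delta)\Big(\Delta E_{j+1}-B\operatorname{adj}(B^*B)\,B^*E_{j+1}\Big).$$
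Then $B^*\Pi=0$.

As a polynomial in the entries of a $p\times p$ matrix $X$, $\det(I+X)$ has at most $p^l$ monomials of degree $l\le p$, all with coefficient $\pm1$. Each entry of $\operatorname{adj}(I+X)$ has at most $p^{l+1}$ such monomials. So (3.1) and (3.11) give
$$\|\Delta-1\|_{\Lambda\eta^8}\le\Lambda\eta,\qquad\|\operatorname{adj}(B^*B)\|_{\Lambda\eta^8}\le\Lambda.$$
Using $(2-\Delta)\Delta=1-(1-\Delta)^2$, $E_{j+2}^*E_{j+1}=0$ and $\Lambda\eta^8\le\eta^7$, we obtain
$$\|\Pi-E_{j+1}\|_{\eta^7}\le\Lambda\eta^2,\qquad\|E_{j+2}^*\Pi\|_{\eta^7}\le\Lambda\eta^3.$$

*Step 3: the new term.* Put $e=e_j\circ\rho_{1/q}-q^{-2\sigma}$. By (II), $\|e\|_{\eta^7}\le2\eta^2$. Take $Y$ from Lemma 3.3, and set $V=V_{j+1}=\Pi Y$ and $g=TV$. Then
$$\|V-E_{j+1}\|_{\eta^4}\le\Lambda\eta^2\le\eta,\qquad\|E_{j+2}^*V\|_{\eta^4}\le\Lambda\eta^3\le\eta^2.$$
This is (I) for $j+1$. Moreover,
$$\big\||g|^2-1-e\big\|_\Lambda\le\Lambda\eta^k,\qquad(L^\gamma H)^*V=0\quad(|\gamma|\le k).\tag{3.12}$$

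*Step 4: the cross term.* We have $H^*g=\sum_\alpha H^*V^{(\alpha)}\Theta_\alpha$, and Leibniz' rule gives
$$H^*\bar L^\alpha V=\sum_{\gamma\le\alpha}(-1)^{|\gamma|}\binom\alpha\gamma\,\bar L^{\alpha-\gamma}\big((L^\gamma H)^*V\big).$$
By (3.12), only terms with $|\gamma|>k$ remain. For these, (3.10), (3.2) and $\|g_i\|_\Lambda\le5$ give
$$\|L^\gamma H\|_{\eta^7}\le10\,q^{\sigma-|\gamma|}\Lambda^{|\gamma|}\sqrt{\gamma!}\le q^\sigma\eta^{4|\gamma|}\sqrt{\gamma!}.$$
Hence $H^*V^{(\alpha)}=0$ for $|\alpha|\le k$. For $|\alpha|>k$, (3.1) and (3.2) give $\|H^*V^{(\alpha)}\|_1\le q^\sigma(C\eta^4)^{|\alpha|}$. By (3.7), $\|\Theta_\alpha\|_\Lambda\le2\Lambda^{|\alpha|}$ for all $\alpha$. Therefore
$$\|H^*g\|_\Lambda\le q^\sigma\sum_{|\alpha|>k}(\Lambda\eta^4)^{|\alpha|}\le q^\sigma\eta^{2k}\le\eta^k.\tag{3.13}$$

*Step 5: the new error.* We have $H+g=q^{(j+1)\sigma}G_{j+1}\circ\rho_{q^{-j-1}}$. By (II),
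$$|H|^2=q^{2(j+1)\sigma}R-1-e-q^{-2\sigma}.$$
So the identity in (II) holds for $j+1$ with
$$e_{j+1}=-q^{2\sigma}\big(|g|^2-1-e+2\operatorname{Re}H^*g\big).$$
By (3.12), (3.13) and (3.6), $\|e_{j+1}\|_{1/\eta}\le\Lambda\eta^3\le\eta^2$. ∎

### 3.6. The limit and its transfer to the sphere

Let $G=\lim G_j$. A word of length $l\le2s$ in the $L_i,\bar L_i$, applied to the $j$-th summand, gives a function that is $O(q^{-j(\sigma-l)})=O(q^{-j/2})$ uniformly on $\mathbb H$. Also
$$\partial_t=-i[\bar L_1,L_1],\qquad\partial_{z_l}=L_l-\tfrac i2\bar z_l\partial_t.$$
So $G$ is a CR map of class $C^s$, and its derivatives of order at most $s$ are $O((1+|z|)^s)$. By (II), $|G|^2=R$.

Furthermore, $|G-E_0\Theta|\le10q^{-\sigma}<\frac14$, while $\Theta(0,t)=e^{it}\Theta(0,0)$ and $|\Theta(0,0)|>\frac12$. Hence
$$G(0,t)\text{ is bounded and has no limit as }t\to\infty.\tag{3.14}$$

Let $p_\infty=(0,\dots,0,1)$. The Cayley transform
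$$\mathcal C(\zeta',\zeta_N)=\Big(\frac{\sqrt2\,\zeta'}{1-\zeta_N},\ i\,\frac{1+\zeta_N}{1-\zeta_N}\Big)$$
maps $\mathbb S^{2N-1}\setminus\{p_\infty\}$ onto $\mathbb H$. Put
$$u=\frac{1-\zeta_N}2,\qquad v=\Big(\frac{\zeta'}{\sqrt2},\frac{1+\zeta_N}2\Big),\qquad J=4s+1.$$
On the sphere $|u|^2+|v|^2=1$. Therefore
$$f=\big(v,\ uv,\ \dots,\ u^{J-1}v,\ R^{-1/2}u^J\,G\circ\mathcal C\big)$$
satisfies $|f|=1$.

Derivatives of $\mathcal C$ of order $l\ge1$ are $O(|u|^{-2l})$, and $|z\circ\mathcal C|=O(|u|^{-1})$. So the derivatives of $G\circ\mathcal C$ of order at most $s$ are $O(|u|^{-3s})$, and those of $u^J\,G\circ\mathcal C$ are $O(|u|)$. Thus $f$ extends across $p_\infty$ as a $C^s$ CR map.

By Bochner's theorem, $f$ extends holomorphically to $\mathbb B^N$ and is $C^s$ on the closed ball. The extension is nonconstant, so by the maximum principle it is a proper map into the unit ball.

Suppose $f$ were $C^\infty$ on a nonempty open subset of the sphere. By Theorem A it would extend holomorphically across $p_\infty$. Restrict its last block to $\zeta'=0$ and divide by $u^J$. Then $G(0,t)$ is the restriction of a map meromorphic at $t=\infty$. Being bounded, it has a limit there, contradicting (3.14).

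So $f$ is nowhere $C^\infty$ on the sphere. It is not rational, because a nonzero polynomial denominator cannot vanish on the whole sphere.

The target dimension is $4m^n+N(4s+1)$, which is at most $5m^n$ for large $m$, since $s=o(m)$. Given a large $N'$, take $m=\lfloor(N'/5)^{1/n}\rfloor$ and append zero components. Since $s\sim m/(192A\log m)$, this proves Theorem B. ∎

The Corollary follows from Theorem A with $\ell=N-1$ and from Theorem B.

## References

[BER] M. S. Baouendi, P. Ebenfelt, L. P. Rothschild, *Real Submanifolds in Complex Space and Their Mappings*, Princeton Univ. Press, 1999.

[D] A. Dor, Proper holomorphic maps between balls in one co-dimension, *Ark. Mat.* 28 (1990).

[F1] F. Forstnerič, Embedding strictly pseudoconvex domains into balls, *Trans. Amer. Math. Soc.* 295 (1986).

[F2] F. Forstnerič, Extending proper holomorphic mappings of positive codimension, *Invent. Math.* 95 (1989).

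[Ha] M. Hakim, Applications holomorphes propres continues de domaines strictement pseudoconvexes de $\mathbb C^n$ dans la boule unité de $\mathbb C^{n+1}$, *Duke Math. J.* 60 (1990).

[H] X. Huang, On a linearity problem for proper holomorphic maps between balls in complex spaces of different dimensions, *J. Differential Geom.* 51 (1999).

[HJX] X. Huang, S. Ji, D. Xu, Several results for holomorphic mappings from $\mathbb B^n$ into $\mathbb B^N$, *Contemp. Math.* 368 (2005).

[HP+] K. Huang, J. Park, A. Skenderi, J. A. Srimurthy, R. Wen, A. Zimmer, Rigidity of proper holomorphic maps between balls with Hölder boundary regularity, arXiv:2602.05795.

[HYY] T. Hu, W. Yin, P. Yuan, Rigidity for proper holomorphic ball maps with degenerate CR Gauss map, arXiv:2610.06219.

[K] A. Källén, Isometric embedding of a smooth compact manifold with a metric of low regularity, *Ark. Mat.* 16 (1978).

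[L] E. Løw, Embeddings and proper holomorphic maps of strictly pseudoconvex domains into polydiscs and balls, *Math. Z.* 190 (1985).

[M] N. Mir, Analytic regularity of CR maps into spheres, *Math. Res. Lett.* 10 (2003), 447–457.

[MZ] N. Mir, D. Zaitsev, Unique jet determination and extension of germs of CR maps into spheres, *Trans. Amer. Math. Soc.* 374 (2021); arXiv:2008.07194.

[N] J. Nash, $C^1$ isometric imbeddings, *Ann. of Math.* 60 (1954).

[PK] S. Pinchuk, S. Khasanov, Asymptotically holomorphic functions and their applications, *Mat. Sb.* 134 (1987).

[S] B. Stensønes, Proper maps which are Lipschitz $\alpha$ up to the boundary, *J. Geom. Anal.* 6 (1996).

[St] E. M. Stein, Singular integrals and estimates for the Cauchy–Riemann equations, *Bull. Amer. Math. Soc.* 79 (1973).
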